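\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dep}[1]{{=}(#1)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\avg}{\frac{1}{|U|}\sum}

\title{Independence and Secrecy:\\
A Polynomial Lower Bound for Secret Sharing on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a secret sharing scheme for a graph every vertex holds a share, the two ends
of any edge determine the secret, and the secret is independent of the shares of
any set that spans no edge. For schemes that need not be linear, the known lower
bounds on the size of a share are logarithmic in the number $n$ of vertices. We
exhibit graphs for which the average share must have $\Omega(n^{1/4})$ bits,
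already for a one-bit secret and even if small constant errors are allowed. We
also show that every $q$-regular bipartite graph without 4-cycles needs shares of
$\Omega(q^{1/3})$ bits. The proof mixes assignments, in a way that resembles the independence atom
of Gr\"adel and V\"a\"an\"anen, and uses a device from differential privacy to
prevent signaling.
\end{abstract}

A secret may be safe because it is hard to compute, or because the available data
say nothing about it. We are concerned with the second kind of safety. In secret
sharing \cite{blakley,shamir} a dealer hands out shares in such a way that some
groups of people can recover a secret while other groups learn nothing. The first
requirement is a dependence and the second is an independence. Gr\"adel and
V\"a\"an\"anen treat both as atomic formulas, with the following meaning:

\begin{definition}[\cite{GV}]
A {\em team} is a set of assignments. Let $x,y,t$ be tuples of variables. A team
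satisfies $\dep{x,y}$ if any two of its assignments that agree on $x$ also agree
on $y$. It satisfies $x\ \bot_t\ y$ if, whenever two of its assignments agree on
$t$, it contains their {\em mix}: an assignment that agrees with the first on $tx$
and with the second on $y$. An empty $t$ is omitted.
\end{definition}

The simplest interesting case of secret sharing is the one in which the minimal
groups that recover the secret are pairs \cite{BD}. These pairs form a graph. If
$s$ is the secret and $x_a$ is the share of the vertex $a$, we want
\begin{equation}\label{atoms}
\dep{x_ax_b,s}\ \text{ for every edge }ab,\qquad
s\ \bot\ x_A\ \text{ for every edgeless set }A,
\end{equation}
where $x_A=(x_a)_{a\in A}$. The dealer picks an assignment at random, so the team
carries probabilities, as in \cite{DHKMV}, and independence is understood in the
probabilistic sense. All our random variables have finite range. It costs nothing
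to allow errors in both requirements:

\begin{definition}\label{scheme}
A {\em scheme with gap} $\gamma>0$ for a graph consists of jointly distributed
random variables $s$ and $x_a$, one for each vertex $a$, with $s$ uniform on
$\{-1,1\}$, such that for some $\kappa\ge0$:
\begin{enumerate}
\item For every edge $ab$ there is a function $R_{ab}$ with values in $\{-1,1\}$
such that $\E[sR_{ab}(x_a,x_b)]\ge\kappa+\gamma$. (Correctness)
\item For every edgeless set $A$ and every function $g$ with values in $[-1,1]$
we have $\E[sg(x_A)]\le\kappa$. (Privacy)
\end{enumerate}
\end{definition}

We take each $R_{ab}$ to be defined on all pairs of values, including pairs that
never occur together. The usual perfect schemes are those with $\kappa=0$ and
$\gamma=1$. If edges err with probability at most $\varepsilon$, and the two
secrets give distributions of $x_A$ at statistical distance at most $\delta$, we
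can take $\gamma=1-2\varepsilon-\delta$. A scheme for a longer secret can be
restricted to two of its secrets, so a lower bound on the length of the shares in
Definition~\ref{scheme} holds for secrets of every length.

How long do the shares have to be? Let us recall what is known for graphs with $n$
vertices. Shares of $O(n/\log n)$ bits always suffice, by a theorem of Erd\H os and
Pyber \cite{EP}. Some graphs need $\Omega(\log n)$ bits, by the work of van Dijk
\cite{vD}, Blundo et al.\ \cite{BDDV} and Csirmaz \cite{Cs07}. To our knowledge
this order of magnitude has not been improved since the 1990s, and it has remained
open whether logarithmic shares suffice for all graphs; see \cite{BF,Be}.

Polynomial lower bounds are known in two neighboring situations. One is when the
minimal groups may be larger than pairs. Csirmaz \cite{Cs97} proved such a bound,
and Beimel \cite{Be} showed that triples are enough for it. The other is when the
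scheme has to be linear. Then some graphs need $\Omega(n^{1/2})$ bits per vertex,
by a theorem of Beimel, G\'al and Paterson \cite{BGP}. But linearity can be a severe
restriction. If privacy is required only for sets of at most two vertices, the
nonlinear schemes of Liu, Vaikuntanathan and Wee \cite{LVW} handle every graph with
shares of $n^{o(1)}$ bits.

We shall prove that with full privacy some graphs need $\Omega(n^{1/4})$ bits per
vertex, whatever the scheme. One step of our proof resembles the argument by which
\cite{GV} removes a variable from a dependence. We state that argument in this form:

\begin{lemma}\label{logical}
$\dep{xy,s}$ and $x\ \bot_t\ ys$ together imply $\dep{ty,s}$.
\end{lemma}

\begin{proof}
Take two assignments that agree on $ty$. The team contains an assignment with the
$x$ of the first and the $ys$ of the second. It agrees with the first on $xy$, and
therefore on $s$. So the two given assignments agree on $s$.
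\end{proof}

Think of $x$ and $y$ as the shares at the ends of an edge, and of $t$ as something
that has been published. As long as $t$ and $y$ do not reveal the secret, $x$ cannot
be independent of $ys$ given $t$. Thus there is still something to be learned about
$x$. To say how much, we use the entropy $H$, the mutual information $I$ and the
relative entropy $D$, all with natural logarithms. A share of $L$ bits has entropy
at most $L$. Besides the elementary properties of these quantities we need only
Pinsker's inequality \cite{CT}: for distributions $P,Q$ and a function $g$ with
values in $[-1,1]$,
\begin{equation}\label{pinsker}
|\E_Pg-\E_Qg|\le\sqrt{2D(P\|Q)}.
\end{equation}
A test that can tell assignments from their mixes is evidence of mutual
information:

\begin{lemma}\label{mix}
Let $x,z,t$ be random variables. Given $t$ and $z$, draw $x'$ from the distribution
of $x$ given $t$ alone. Then every function $\phi$ with values in $[-1,1]$ satisfies
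$$\bigl(\E\phi(z,x)-\E\phi(z,x')\bigr)^2\le 2I(x;z\mid t).$$
\end{lemma}

\begin{proof}
The relative entropy of the distribution of $(t,z,x)$ with respect to that of
$(t,z,x')$ is $I(x;z\mid t)$. Apply (\ref{pinsker}).
\end{proof}

We would like to use this many times, for different neighbors $y$, adding what we
have learned to $t$ each time, until the entropy of $x$ is used up. The obstacle is
a form of the signaling discussed in \cite{GV}. We cannot publish $ys$, since it
contains the secret. If we publish the share of another neighbor of $y$ instead,
that share reveals the secret to all of its own neighbors, and they are lost for
later steps.

Suppose the employees of a company serve on many large committees, and any two
committees have few members in common. One committee after another announces a
noisy statistic of its members' salaries. We may hope that:
\begin{equation}\label{hope}
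\begin{array}{l}
\mbox{\it The announcements tell much about a typical salary, and yet}\\
\mbox{\it they could have been made without asking anyone on the next committee.}
\end{array}
\end{equation}
There is no contradiction here if the salaries are strongly correlated. We shall
arrange (\ref{hope}) with shares in the place of salaries. The committees are
organized as follows:

\begin{definition}\label{config}
Let $q,r\ge1$. A {\em $(q,r)$-configuration} is a bipartite graph with a nonempty
set $V$ of {\em points} and a set $U$ of {\em blocks}, $|U|\ge|V|$, such that:
\begin{enumerate}
\item Every block has degree $q$, and all points have the same degree $d$.
\item Two distinct blocks have at most $r$ common neighbors.
\item For some $\lambda$, any two distinct points have either $0$ or $\lambda$
common neighbors.
\end{enumerate}
\end{definition}

We write $m=|V|$ and treat a block as the set of its neighbors. Counting edges
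gives $dm=q|U|$. An average over one block changes very little if the points of a
random other block are left out:

\begin{lemma}\label{average}
Suppose $r\le q/2$. Let $u$ be a block, and let $a_w\in[-2,2]$, $w\in u$, be numbers
with mean $a$. For a block $v\ne u$ let $a^v$ be the mean of the $a_w$ over
$u\setminus v$. Then
$$|a^v-a|\le\frac{8r}{q}\qquad\text{and}\qquad
\avg_{v\ne u}(a^v-a)^2\le\frac{16}{m}.$$
\end{lemma}

\begin{proof}
Put $b_w=a_w-a$. Then $|b_w|\le4$, $\sum_{w\in u}b_w=0$ and
$\sum_{w\in u}b_w^2\le4q$. We have
$$a^v-a=-\frac{1}{|u\setminus v|}\sum_{w\in u\cap v}b_w,
\qquad |u\setminus v|\ge q/2.$$
This gives the first claim. Two distinct points of $u$ lie in exactly $\lambda$
common blocks, so
$$\sum_{v\in U}\Bigl(\sum_{w\in u\cap v}b_w\Bigr)^2
=d\sum_{w}b_w^2+\lambda\sum_{w\ne w'}b_wb_{w'}
=(d-\lambda)\sum_wb_w^2\le4dq.$$
Hence the second quantity is at most $(2/q)^2\cdot4dq/|U|=16/m$.
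\end{proof}

Next we need the right kind of noise. If $\mu$ is a distribution with finite
support $Z$, and $F$ is a real function on $Z$, let $\mu[F]$ be the distribution on
$Z$ proportional to $\mu(z)e^{F(z)}$. Drawing from $\mu[F]$ is the exponential
mechanism of McSherry and Talwar \cite{MT}, which Kasiviswanathan et al.\
\cite{KLNRS} used to fit a hypothesis to data privately. It matters greatly to us
that a small perturbation costs only its square in relative entropy. This is the
idea behind the composition theorem of Dwork, Rothblum and Vadhan \cite{DRV}.
Differential privacy has also been played off against a cryptographic task before,
namely against traitor tracing in \cite{DNRRV}. The facts we use are standard and
quickly proved:

\begin{lemma}\label{tilt}
Let $F$ and $\Delta$ be real functions on $Z$.
\begin{enumerate}
\item $\E_{\mu[F]}F\ge F(z)+\ln\mu(z)$ for every $z\in Z$.
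\item $D(\mu[F]\,\|\,\mu[F+\Delta])\le2\max|\Delta|$.
\item If $\max|\Delta|\le1$, then
$D(\mu[F]\,\|\,\mu[F+\Delta])\le\E_{\mu[F]}\Delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $0\le D(\mu[F]\|\mu)=\E_{\mu[F]}F-\ln\sum_z\mu(z)e^{F(z)}$. Keeping one
term of the sum gives the first claim. Also
$$D(\mu[F]\,\|\,\mu[F+\Delta])=\ln\E_{\mu[F]}e^\Delta-\E_{\mu[F]}\Delta.$$
This gives the second claim. The third follows from $\ln c\le c-1$ and from
$e^c\le1+c+c^2$ for $|c|\le1$.
\end{proof}

Now fix a $(q,r)$-configuration and a scheme for it with gap $\gamma$. Put
$$k=\min\{q^{1/3},\,q/r\},\qquad\beta=k/8,$$
and assume for the time being that $k\ge2$, so that $r\le q/2$. We write $x_w$ for
the share of a point $w$, $x$ for the tuple of all these shares, and $y_u$ for the
share of a block $u$. Let $z_u=(y_u,s)$, let $\mu_u$ be its distribution, and let
$Z_u$ be the support of $\mu_u$. We shall publish an imitation of $z_u$ that is
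fitted to the shares of the points alone.

\begin{definition}\label{transcript}
The {\em transcripts} $t_0,t_1,\dots$ are the following random variables. The
transcript $t_0$ is the empty sequence. Suppose $t_j$ has been defined, jointly with
the scheme. For a value $\tau$ of $t_j$, a block $u$, a point $w\in u$, and
$z=(\eta,\sigma)\in Z_u$, let
\begin{align*}
g_{uw}(\eta,\tau)&=\E[R_{uw}(\eta,x_w)\mid t_j=\tau],\\
\psi^\tau_{uw}(z)&=\sigma R_{uw}(\eta,x_w)-\sigma g_{uw}(\eta,\tau),\\
f^\tau_u(z)&=\frac1q\sum_{w\in u}\psi^\tau_{uw}(z).
\end{align*}
Using fresh randomness, choose a uniform block $u_{j+1}$. If $u_{j+1}=u$ and
$t_j=\tau$, draw $\hat z_{j+1}$ from $\mu_u[\beta f^\tau_u]$. Then
$t_{j+1}=(t_j,u_{j+1},\hat z_{j+1})$.
\end{definition}

Every sequence of $j$ pairs $(u,z)$ with $z\in Z_u$ is a value of $t_j$ with
positive probability, so $g_{uw}$ is defined for all such sequences. The functions
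$g_{uw}$ and the distributions $\mu_u$ are fixed tables. They depend on the scheme,
but not on the shares that were actually dealt. The number
$\psi^\tau_{uw}(z)\in[-2,2]$ depends on those shares only through $x_w$. It says how
much better $z$ fits the actual $x_w$ than it fits, on average, an $x_w$ mixed in
from another assignment with the same transcript.

Thus the transcript is computed from $x$ and fresh randomness. It does use the
shares on any given block $v$, and each of these would let $v$ recover the secret.
Nevertheless, for a long time it sends almost no signal to a typical block:

\begin{lemma}\label{signal}
For every $j\ge0$ and all functions $g_v$, $v\in U$, with values in $[-1,1]$,
$$\avg_{v\in U}\E[s\,g_v(y_v,t_j)]\le\kappa+k\sqrt{j/m}.$$
\end{lemma}

\begin{proof}
For each block $v$ define a second sequence $t^v_0,t^v_1,\dots$ by the procedure of
Definition~\ref{transcript}, keeping the same tables $g_{uw}$ but replacing
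$f_u^\tau$ by
$$f_u^{\tau,v}(z)=\frac{1}{|u\setminus v|}\sum_{w\in u\setminus v}\psi^\tau_{uw}(z)
\quad\text{if }u\ne v,\qquad f_v^{\tau,v}(z)=0.$$
Then $t^v_j$ is computed from $(x_w)_{w\notin v}$ and fresh randomness. The vertex
$v$ and the points outside it form an edgeless set. Averaging over the fresh
randomness and applying Privacy, we get
\begin{equation}\label{simulated}
\E[s\,g_v(y_v,t_j^v)]\le\kappa.
\end{equation}

Let us compare one step of the two procedures. Fix a value of $x$, a sequence
$\tau$ and a block $u$, and put $\Delta_v=\beta(f^{\tau,v}_u-f^\tau_u)$.
Lemma~\ref{average}, applied for each $z\in Z_u$ to the numbers
$\psi^\tau_{uw}(z)$, gives
$$|\Delta_v(z)|\le\frac{kr}{q}\le1\quad(v\ne u),\qquad
\avg_{v\ne u}\Delta_v(z)^2\le\frac{16\beta^2}{m}.$$
Moreover $|\Delta_u(z)|\le2\beta$. We use Lemma~\ref{tilt}(3) for $v\ne u$ and
Lemma~\ref{tilt}(2) for $v=u$. Since $\mu_u[\beta f_u^\tau]$ does not depend on
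$v$, and since $|U|\ge m$ and $k\ge2$, we obtain
\begin{equation}\label{step}
\avg_{v\in U}D\bigl(\mu_u[\beta f^\tau_u]\,\big\|\,\mu_u[\beta f_u^{\tau,v}]\bigr)
\le\frac{16\beta^2+4\beta}{m}=\frac{k^2/4+k/2}{m}\le\frac{k^2}{2m}.
\end{equation}

Let $D_v$ be the relative entropy of the distribution of $(s,y_v,x,t_j)$ with
respect to that of $(s,y_v,x,t^v_j)$. The first three coordinates have the same
distribution in both, and both procedures choose their blocks uniformly. By the
chain rule,
$$D_v=\sum_{i<j}\ \avg_{u\in U}
\E\,D\bigl(\mu_u[\beta f^{t_i}_u]\,\big\|\,\mu_u[\beta f_u^{t_i,v}]\bigr).$$
The expectation is over $(x,t_i)$ in the original procedure, and the distribution
of this pair is the same for every $v$. So (\ref{step}) shows that the mean of
$D_v$ over $v\in U$ is at most $jk^2/(2m)$. By (\ref{pinsker}) and
(\ref{simulated}),
$$\E[s\,g_v(y_v,t_j)]\le\kappa+\sqrt{2D_v}.$$
The lemma follows by averaging over $v$, as the square root is concave.
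\end{proof}

This is the second half of (\ref{hope}). The first half gives the lower bound:

\begin{theorem}\label{main}
Consider a scheme with gap $\gamma$ for a $(q,r)$-configuration. Let $h_V$ be the
mean entropy of the shares of the points, and $h_U$ that of the shares of the
blocks. Then
$$h_U+h_V\ \ge\ \frac{\gamma^4}{128}\,\min\{q^{1/3},\,q/r\}-1.$$
\end{theorem}

\begin{proof}
Note that $\gamma\le1$. There is nothing to prove if $k<2$, or if
$h_U+1\ge\gamma k/32$. So we assume that neither holds. As
$H(z_u)\le H(y_u)+\ln2$, we then have
\begin{equation}\label{small}
\avg_{u\in U}H(z_u)\le\frac{\gamma k}{32}=\frac{\gamma\beta}{4}.
\end{equation}
Put $J=\gamma^2m/(16k^2)$ and fix an integer $j$ with $0\le j\le J$.

We first show that the true $z_u$ fits the points of $u$ well. Let $g_u$ be the
mean of the functions $g_{uw}$ over $w\in u$. It has values in $[-1,1]$, and by
Correctness
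$$\E f_u^{t_j}(z_u)\ge\kappa+\gamma-\E[s\,g_u(y_u,t_j)].$$
Since $k\sqrt{j/m}\le\gamma/4$, Lemma~\ref{signal} gives
\begin{equation}\label{true}
\avg_{u\in U}\E f_u^{t_j}(z_u)\ge\frac{3\gamma}{4}.
\end{equation}

We next show that the imitation fits them nearly as well. For $w\in u$ let
$$c_{uw}=\E\bigl[\psi^{t_j}_{uw}(\hat z_{j+1})\bigm|u_{j+1}=u\bigr].$$
Conditioning on $u_{j+1}=u$ does not change the joint distribution of the secret,
the shares and $t_j$. For each value of these variables apply Lemma~\ref{tilt}(1)
with $F=\beta f_u^{t_j}$ and $z=z_u$. Taking expectations and dividing by $\beta$,
we get
$$\frac1q\sum_{w\in u}c_{uw}\ge\E f_u^{t_j}(z_u)-\frac{H(z_u)}{\beta}.$$
By (\ref{small}) and (\ref{true}), the mean of $c_{uw}$ over the $q|U|$ edges is at
least $\gamma/2$. So the mean of $c_{uw}^2$ is at least $\gamma^2/4$.

Now we mix. Condition on $u_{j+1}=u$, let $w\in u$, and apply Lemma~\ref{mix} to
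$x_w$, $\hat z_{j+1}$ and $t_j$, with the test
$\phi((\eta,\sigma),\xi)=\sigma R_{uw}(\eta,\xi)$. By the definition of $g_{uw}$,
the difference of the two expectations in that lemma is exactly $c_{uw}$. Hence
$$I(x_w;\hat z_{j+1}\mid t_j,\,u_{j+1}=u)\ge c_{uw}^2/2.$$
For $w\notin u$ the left side is at least $0$. As $u_{j+1}$ is uniform and
independent of $(x,t_j)$, it follows that
$$\sum_{w\in V}\bigl(H(x_w\mid t_j)-H(x_w\mid t_{j+1})\bigr)
\ge\avg_{u\in U}\ \sum_{w\in u}\frac{c_{uw}^2}{2}\ge\frac{q\gamma^2}{8}.$$

Finally we add these inequalities for $j=0,\dots,\lfloor J\rfloor$. There are at
least $J$ of them, and the left sides telescope to at most
$\sum_wH(x_w)=mh_V$. Using $q\ge k^3$, we conclude that
$$h_V\ge\frac{Jq\gamma^2}{8m}=\frac{\gamma^4q}{128k^2}\ge\frac{\gamma^4k}{128}.$$
\end{proof}

The two terms of the minimum are equal for the points and hyperplanes of a
four-dimensional affine space. This yields the bound we promised:

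\begin{corollary}\label{poly}
There are explicit bipartite graphs $G_n$ on $n$ vertices such that, for every
fixed $\gamma>0$, the entropies of the shares in any scheme for $G_n$ with gap
$\gamma$ add up to $\Omega(n^{5/4})$. In particular, the average share has
$\Omega(n^{1/4})$ bits.
\end{corollary}

\begin{proof}
Let $p$ be a prime, let $V=\mathbb{F}_p^4$, and let $U$ be the set of affine
hyperplanes of $V$, each joined to its points. Then $m=p^4$ and
$|U|=p+p^2+p^3+p^4\le2p^4$. A hyperplane has $p^3$ points, and two distinct
hyperplanes share at most $p^2$ points. A point lies on $1+p+p^2+p^3$ hyperplanes,
and two distinct points lie on $1+p+p^2$. So this is a $(p^3,p^2)$-configuration.
By Theorem~\ref{main} the sum of the entropies is at least
$$m(h_U+h_V)\ge p^4\Bigl(\frac{\gamma^4p}{128}-1\Bigr).$$
For $n\ge48$, Bertrand's postulate gives a prime $p$ between $\frac12(n/3)^{1/4}$
and $(n/3)^{1/4}$. Add isolated vertices to obtain $G_n$.
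\end{proof}

Csirmaz and Ligeti \cite{CL} constructed particular regular graphs of large girth
whose shares must grow with the degree. Among bipartite graphs such growth is
unavoidable:

\begin{corollary}
In any scheme with gap $\gamma$ for any $q$-regular bipartite graph without
4-cycles, the mean entropy of a share is at least $\gamma^4q^{1/3}/256-1/2$.
\end{corollary}

\begin{proof}
Such a graph is a $(q,1)$-configuration with $\lambda=1$ and $|U|=|V|$.
\end{proof}

Sharing the secret separately along each edge takes $q$ bits per vertex. So for
these graphs the optimal share size for a one-bit secret is polynomially related to
the degree, whatever the number of vertices.

Note that Privacy was used only in (\ref{simulated}), and only for sets consisting
of one block and the points outside it. Corollary~\ref{poly} therefore also applies
to the robust conditional disclosure of secrets of \cite{ABNP}, with $x_w$ and $y_u$
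as the messages of the two parties. It gives messages of $\Omega(n^{1/4})$ bits on
input domains of size at most $n$, even if only one of the two parties may send
messages for several inputs with the same randomness.

\medskip\noindent{\bf Remark. } The probabilities cannot be dropped from the
hypotheses we have used. For any of our configurations, with $n$ vertices, the atoms
$$\dep{y_ux_w,s}\quad(w\in u),\qquad s\ \bot\ y_v(x_w)_{w\notin v}\quad(v\in U)$$
hold in a team in which $s$ takes both values and every share has $O(\log n)$ bits.
Let $y_u$ range over the pairs $(i,\sigma)$ and $x_w$ over the triples
$(u',i',\sigma')$, where $i,i'\in\{0,\dots,q\}$ are tags, $\sigma,\sigma'$ are signs
and $u'$ is a block. Let the edge $uw$ decode to $\sigma'$ if $(u',i')=(u,i)$, and
to $\sigma$ otherwise. Take all assignments in which every edge decodes to $s$. Any
values of $x$ and $s$ can be completed to such an assignment, by giving each block
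the sign $s$ and a tag that none of its $q$ points carries. To change the secret to
$s'$ while keeping $y_v=(i,\sigma)$ and the shares of the points outside $v$, put
$x_w=(v,i,s')$ for all $w\in v$ and complete the other blocks in the same way. So
the mixes all exist here, and the lower bound comes from asking that they occur with
about the right frequency.

\medskip

The worst-case share size for graphs now lies between $n^{1/4}$ and $n/\log n$, up
to constant factors, and we do not know the right exponent. There is also the
question of very long secrets. The {\em information ratio} of a graph is the
infimum, over perfect schemes for secrets of all lengths, of the length of the
longest share divided by the length of the secret.

\medskip
\noindent{\bf Problem:\ }Are there graphs on $n$ vertices whose information ratio
is $n^{\Omega(1)}$?

\medskip

\noindent
For secrets of $\ell$ bits Corollary~\ref{poly} gives the ratio
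$\Omega(n^{1/4}/\ell)$, which is polynomial as long as $\ell\le n^{1/4-\varepsilon}$
for a fixed $\varepsilon>0$. For unbounded $\ell$ our argument does not improve on
the logarithmic bounds of \cite{vD,BDDV,Cs07}.

\end{document}
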